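# Braided module categories over quantum groups: classification and Langlands duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an almost simple complex group and let $q=e^{\pi i\tau}$ not be a root of unity. Braided module categories over $\mathrm{Rep}_qG$ label line defects in skein theory. We identify those with finite-dimensional morphism spaces with families of module categories over Soergel bimodules, indexed by the Gukov–Witten parameters. We deduce a complete list of the semisimple ones. We also deduce Langlands duality: the 2-categories for $(G,\tau)$ and $(G^\vee,-1/r\tau)$ are equivalent. The main tool is a monoidal Kostant–Whittaker functor for quantum groups. It also proves the quantum K-theoretic Satake conjecture of Cautis and Kamnitzer for simply laced groups at every such $q$.

## 1. Introduction

### 1.1 Setting

Let $G$ be a connected almost simple complex group of any isogeny type, with roots $\Phi$, Weyl group $W$ and character lattice $X\subset\mathfrak h^*$. Normalise the invariant form by $(\alpha,\alpha)=2d_\alpha$, with $d_\alpha=1$ for short roots. We use it to place the coroots $\alpha^\vee=\alpha/d_\alpha$ and the cocharacter lattice $Y$ in $\mathfrak h^*$.

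Fix $\tau\in\mathbb C\setminus\mathbb Q$ and put $q^a=e^{\pi i\tau a}$ and $q_\alpha=q^{d_\alpha}$. Let $\mathcal C=\mathrm{Rep}_qG$ be the category of finite-dimensional $U_q\mathfrak g$-modules with weights in $X$, with its braiding $\sigma$.

Module categories are $\mathbb C$-linear, additive, idempotent complete and essentially small. A *braided module category* is a left $\mathcal C$-module category with natural automorphisms $e_{V,M}$ of $V\triangleright M$ such that
$$
\begin{aligned}
e_{U,V\triangleright M}&=\sigma_{V,U}\,(1_V\triangleright e_{U,M})\,\sigma_{U,V},\\
e_{U\otimes V,M}&=(1_U\triangleright e_{V,M})\,\sigma_{V,U}\,(1_V\triangleright e_{U,M})\,\sigma_{V,U}^{-1}.
\end{aligned}\tag{1}
$$
Loops around $M$ give an action of the character ring $Z=\mathbb C[X]^W$ on every object $M$. Call the category *admissible* if each object is killed by an ideal of finite codimension in $Z$. This is automatic if the category is Hom-finite, that is, has finite-dimensional morphism spaces. *Semisimple* means Hom-finite with semisimple endomorphism algebras.

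Let $\mathrm{BrMod}(G,\tau)$ be the 2-category of admissible braided module categories, braided module functors and module natural transformations.

### 1.2 Results

Put
$$\mathcal E=\mathfrak h^*/(X+\tau^{-1}Y).$$
For $\tau\notin\mathbb R$ this is the product of the compact maximal tori of $G$ and $G^\vee$. So $\mathcal E/W$ is the space of the parameters $(\alpha,\eta)$ of Gukov–Witten surface operators [GW].

For $\xi=[\lambda]\in\mathcal E$, let $W_\xi$ be its stabiliser in $W$, and put
$$\Phi_\xi=\{\alpha\in\Phi:(\lambda,\alpha)\in d_\alpha\mathbb Z+\tau^{-1}\mathbb Z\}.$$
The group $W_\xi$ preserves $\Phi_\xi$ and contains its reflections. Hence $\Phi_\xi$ is a root system and $W_\xi=W_\xi^\circ\rtimes\Omega_\xi$. Here $W_\xi^\circ$ is the Weyl group of $\Phi_\xi$, and $\Omega_\xi$ is the stabiliser of $\Phi_\xi^+=\Phi_\xi\cap\Phi^+$.

Let $R$ be the ring of formal power series in $x\in\mathfrak h^*$, with maximal ideal $\mathfrak m$. Let $R_w$ be the bimodule $R$ with the left action twisted by $w$. Define $\mathbb S_\xi$ as the full subcategory of $R$-bimodules generated, under tensor products, finite sums and summands, by
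$$B_s=R\otimes_{R^s}R\quad(s\text{ a simple reflection of }W_\xi^\circ),\qquad R_g\quad(g\in\Omega_\xi).$$
Only finitely many such categories occur, and they do not involve $q$. Let $\mathrm{Mod}(\mathbb S_\xi)$ be the 2-category of $\mathbb S_\xi$-module categories in which each object is killed by a power of $\mathfrak m$.

**Theorem A.** *There is an equivalence of 2-categories*
$$\mathrm{BrMod}(G,\tau)\simeq\prod_{\xi\in\mathcal E/W}\mathrm{Mod}(\mathbb S_\xi).$$
*It preserves and reflects Hom-finiteness and semisimplicity.*

**Theorem B.** *Indecomposable semisimple braided module categories over $\mathrm{Rep}_qG$ are classified by a point $\xi\in\mathcal E/W$ together with an $\Omega_\xi$-conjugacy class of pairs*
$$H\le\Omega_\xi,\qquad\psi\in H^2(H,\mathbb C^\times).$$
*For $H=1$ the category consists of the summands of the modules $V\otimes L(\lambda)$, $V\in\mathcal C$. Here $L(\lambda)$ is the simple module of highest weight $\lambda$, and $\lambda\in\xi$ is dominant and regular in the sense of §2.*

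For example, $\xi=0$ gives $\mathcal C$ itself. The case $\Phi_\xi=\emptyset$, $H=1$ gives the categories of Verma modules in [FRS]. For $SL_2$ the full list consists of these, the twist of $\mathcal C$ by the central element $-1$, and two further categories. The last two have $H=\mathbb Z/2$ and $(\lambda,\alpha^\vee)\in\{\frac12,\frac12+\tau^{-1}\}$.

**Theorem C (Langlands duality).** *Let $r=\max d_\alpha$. There is an equivalence*
$$\mathrm{BrMod}(G,\tau)\simeq\mathrm{BrMod}\big(G^\vee,-1/(r\tau)\big).$$
*It acts on parameters by $\lambda\mapsto\tau\lambda$, preserves Hom-finiteness and semisimplicity, and sends $\mathrm{Rep}_qG$ to $\mathrm{Rep}_{q^\vee}G^\vee$, where $q^\vee=e^{-\pi i/(r\tau)}$.*

Let $\mathcal A$ be the annular category of $\mathcal C$ (§3). It is the category of free equivariant modules over the reflection equation algebra $\mathcal O_q(G)$. For a sequence $\underline\lambda=(\lambda_1,\dots,\lambda_m)$ of minuscule dominant weights, put $V_{\underline\lambda}=L(\lambda_m)\otimes\dots\otimes L(\lambda_1)$. Let $Gr^{\underline\lambda}\to Gr$ be the corresponding convolution variety over the affine Grassmannian of $G^\vee$.

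**Theorem D.** *Let $G$ be simply connected.*

1. *There is a fully faithful monoidal functor from $\mathcal A$ to $Z$-bimodules.*
2. *If $G$ is also simply laced, there are isomorphisms*
$$\mathcal A(V_{\underline\lambda},V_{\underline\mu})\cong K^{G\times\mathbb C^\times}\big(Gr^{\underline\lambda}\times_{Gr}Gr^{\underline\mu}\big)\otimes_{\mathbb Z[\ell^{\pm1}]}\mathbb C$$
*carrying composition to convolution. Here $G$ acts as the universal cover of $G^\vee$, and the loop rotation character $\ell$ is sent to $q^2$.*

### 1.3 Earlier work

Ben-Zvi, Brochier and Jordan [BBJ] identified braided module categories with modules over the annular category, and described them by quantum moment maps. Examples come from quantum symmetric pairs [Ko], quantum conjugacy classes [Mu] and the small braidings of Franke, Runkel and Schomerus [FRS]. The last paper points out the analogy with Gukov–Witten operators. Skein theory with such defects is developed in [CJR].

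The classification results I know concern module categories for $SL_2$ [EO], type A module categories with Levi fusion rules [Ho], and formal quantisations of symmetric pairs [DNTY].

For $U\mathfrak g$, the relation between Harish-Chandra bimodules and Soergel bimodules is due to Bernstein–Gelfand [BG] and Soergel [So]. Non-integral and monodromic versions are in [Vu1, LY]. For quantum groups, Vu [Vu2] treats the principal block at odd roots of unity. Theorem D(1) is a quantum analogue of a theorem of Bezrukavnikov and Finkelberg [BF].

Langlands duality is conjectured for skein modules of 3-manifolds [Jor]. Related dualities for affine Hecke categories of loop groups are proved in [DLYZ]. Cautis and Kamnitzer conjectured the isomorphism in Theorem D(2), up to localisation in $q$, and proved it for $SL_n$ [CK].

To my knowledge Theorems A–C are new, as is Theorem D outside type A. I make no claim about skein modules of 3-manifolds, or about the Cautis–Kamnitzer conjecture at $q=1$ or in non-simply-laced type.

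Sections 2–4 reduce the problem to one monoidal category for each $\xi$. The main construction, in §5, identifies that category. In particular it rules out a twist by a 3-cocycle on $\Omega_\xi$, which would alter the list in Theorem B.

## 2. Category $\mathcal O$

### Parameters

Let $S=\mathbb C[X]=\mathbb C[T]$, with basis $t^\nu$, so that $Z=S^W$. We view $S$ as a ring of functions on $\mathfrak h^*$ by
$$t^\nu(\lambda)=q^{2(\nu,\lambda+\rho)}.$$
This gives a surjection $\lambda\mapsto t_\lambda\in T$ whose fibres are the cosets of $\tau^{-1}Y$. It carries the dot action of $W$ to the usual action. The image of the set $X^+$ of dominant weights of $G$ is Zariski dense.

The *central character* $\chi_\lambda$ is the image of $t_\lambda$ in $T/W$. Its *type* is the class of $\lambda$ in $\mathcal E/W$. The homomorphisms $Z\to S$, $z\mapsto z(\cdot+\mu)$, for $\mu\in X$, are pairwise distinct.

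Write $\Phi_\lambda=\Phi_\xi$ for $\xi=[\lambda]$. For $\alpha\in\Phi_\lambda$ define an integer $n_\alpha(\lambda)$ by $t^\alpha(\lambda)=q_\alpha^{2n_\alpha(\lambda)}$. The coset $\lambda+X$ embeds in $T$, and the stabiliser of its image is $W_\xi$. The resulting action $\bullet$ of $W_\xi$ on $\lambda+X$ satisfies
$$s_\alpha\bullet\mu=\mu-n_\alpha(\mu)\alpha,\qquad n_{w\alpha}(w\bullet\mu)=n_\alpha(\mu).$$
Also $n_\alpha(\mu+\nu)=n_\alpha(\mu)+(\nu,\alpha^\vee)$ for $\nu\in X$.

The $W_\xi^\circ$-orbits are called *linkage classes*. Call $\lambda$

- *dominant* if $n_\alpha(\lambda)\ge0$ for all $\alpha\in\Phi_\lambda^+$, so that $\lambda$ is the highest element of its linkage class;
- *regular* if $t_\lambda$ has trivial stabiliser in $W$;
- *good* if it is regular or $G$ is simply connected.

Every coset of $X$ contains a dominant regular weight.

### Modules

A weight module is an $\mathfrak h^*$-graded $U_q\mathfrak g$-module on which $K_\gamma$ acts in degree $\nu$ by $q^{(\gamma,\nu)}$. We allow all $\gamma\in\mathfrak h^*$. A *deformed* weight module is defined in the same way over $R$, with $K_\gamma$ acting by $q^{(\gamma,\nu+x)}$. We use
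$$\Delta E_i=E_i\otimes1+K_{\alpha_i}\otimes E_i,\qquad\Delta F_i=F_i\otimes K_{-\alpha_i}+1\otimes F_i,$$
and $\sigma=\mathrm{flip}\circ q^{(\mathrm{wt},\mathrm{wt})}\circ\Theta$ with $\Theta\in1+\prod_{\beta>0}U^-_{-\beta}\otimes U^+_\beta$.

The braiding is defined whenever one factor lies in $\mathcal C$. So $e_{V,N}=\sigma_{N,V}\sigma_{V,N}$ satisfies (1) on weight modules [FRS], and in the same way on deformed ones.

Let $M(\lambda)$ and $\hat M(\lambda)$ be the Verma module and its deformation, with highest weight vector $v_\lambda$. Let $\hat{\mathcal O}$ be the category of finitely generated, locally $U^+$-finite deformed weight modules.

By [DK, §1.9], the Shapovalov determinant in degree $\lambda-\gamma$ is a nowhere vanishing function times
$$\prod_{\alpha>0,\,n>0}(t^\alpha(\lambda)-q_\alpha^{2n})^{\mathrm{Par}(\gamma-n\alpha)},$$
where $\mathrm{Par}$ is Kostant's partition function. We use its standard consequences. See [Jos, Ch. 4], and for the formal arguments [Hu, Chs. 3, 5] and [Fi].

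**(O1)** The Jantzen filtration satisfies
$$\sum_{k>0}\mathrm{ch}\,M(\mu)^k=\sum_{\alpha\in\Phi_\mu^+,\ n_\alpha(\mu)>0}\mathrm{ch}\,M(s_\alpha\bullet\mu).$$
So the highest weight of each composition factor of $M(\mu)$ is reached from $\mu$ by steps $\nu\mapsto s_\alpha\bullet\nu$ with $\alpha>0$ and $n_\alpha(\nu)>0$. The module $M(\mu)$ is simple exactly when no such step starts at $\mu$.

**(O2)** The category $\hat{\mathcal O}$ is the direct sum of components indexed by linkage classes. For dominant $\lambda$, $\mathrm{Hom}(\hat M(\lambda),N)$ is the degree $\lambda$ part of the corresponding component of $N$. Hence $\hat M(\lambda)$ and all $V\otimes\hat M(\lambda)$ are projective.

**(O3)** The module $V\otimes\hat M(\lambda)$ has a Verma flag with factors $\hat M(\lambda+\mu)$, where $\mu$ runs over the weights of $V$. Verma flags pass to summands, and can be ordered with higher weights as submodules. The projective cover $\hat P(\mu)$ of $L(\mu)$ satisfies $(\hat P(\mu):\hat M(\nu))=[M(\nu):L(\mu)]$.

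**Lemma 2.1.** *If $\lambda$ is dominant and regular, every $\hat P(\mu)$ with $\mu\in\lambda+X$ is a summand of some $V\otimes\hat M(\lambda)$.*

*Proof.* Write $\mathrm{ch}\,L(\mu)=\sum a_\nu\,\mathrm{ch}\,M(\nu)$, with $a_\mu=1$. Then
$$\dim\mathrm{Hom}(V\otimes\hat M(\lambda),L(\mu))=\sum_\nu a_\nu\dim V[\nu-\lambda].$$
A step as in (O1) increases $|\nu-\lambda|^2$ by $2d_\alpha n_\alpha(\nu)n_\alpha(\lambda)>0$. So the right side equals $1$ for the virtual representation whose character is the orbit sum of $\mu-\lambda$. It is therefore nonzero for some $V$. ∎

## 3. The annular category

Take $\mathcal C$ strict. Let $\mathcal A$ be the linear monoidal category obtained from $\mathcal C$ by adjoining automorphisms $e_V$, natural for morphisms of $\mathcal C$, subject to
$$e_U\otimes1_V=\sigma_{V,U}(1\otimes e_U)\sigma_{U,V},\qquad e_{U\otimes V}=(1\otimes e_V)\sigma_{V,U}(1\otimes e_U)\sigma_{V,U}^{-1}.\tag{2}$$
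By (1), braided module categories are exactly $\mathcal A$-module categories, and likewise for functors and transformations. The category $\mathcal A$ is rigid, and $e_{\mathbf 1}=1$.

This section proves versions of results in [BBJ, JL, BG] for all our $q$ and $G$. The use of canonical bases follows Baumann [Bau].

**Lemma 3.1.** *Put $c_L=\mathrm{ev}_L(1\otimes e_L):L^*\otimes L\to\mathbf 1$. Then $\mathcal A(V,V')$ is spanned by the morphisms $(1_{V'}\otimes c_L)\phi$, with $L$ simple and $\phi\in\mathcal C(V,V'\otimes L^*\otimes L)$.*

*Proof.* By naturality, allowing all $L$ gives the same span. The second relation in (2) gives
$$c_L\otimes c_{L'}=c_{L'\otimes L}\circ(1_{L^*}\otimes\sigma_{L,L'^*\otimes L'}),$$
so the span is closed under composition. It contains $\mathcal C$. By the zigzag identity it contains all $1\otimes e_L$.

The identity $\mathrm{ev}_L\,e_{L^*\otimes L}=\mathrm{ev}_L$ gives $\mathrm{ev}_L\sigma_{L,L^*}(1\otimes e_{L^*}^{-1})=c_L\sigma_{L,L^*}$. The pairing $\mathrm{ev}_L\sigma_{L,L^*}$ is nondegenerate, so the span also contains all $1\otimes e_{L^*}^{-1}$. By the first relation in (2), it contains all $1\otimes e^{\pm1}\otimes1$. ∎

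For $p\in\mathcal A(\mathbf 1,V)$, let $\langle p\rangle(\lambda)\in V[0]$ be the coefficient of $v_\lambda$ in $p(v_\lambda)\in V\otimes M(\lambda)$.

**Proposition 3.2.**

(a) *We have $\mathcal A(\mathbf 1,V)=\bigoplus_{\nu\in X^+}\mathcal C(\mathbf 1,V\otimes L(\nu)^*\otimes L(\nu))$. The map $p\mapsto\langle p\rangle$ embeds this space in $V[0]\otimes S$, and identifies $\mathrm{End}_{\mathcal A}(\mathbf 1)$ with $Z$.*

(b) *If $G$ is simply connected, $\mathcal A(\mathbf 1,V)$ is generated over $Z$ by $\dim V[0]$ elements $p_b$ such that, up to a unit of $S$,*
$$\det(\langle p_b\rangle)=\prod_{\alpha>0,\,n>0}(t^\alpha-q_\alpha^{2n})^{\dim V[n\alpha]}.\tag{3}$$

*Proof.* (a) For $l\in L$, the coefficient of $v_\lambda$ in $e(l\otimes v_\lambda)$ is $K_{2\lambda}l$. So for $p=(1\otimes c_{L(\nu)})\phi$ we have
$$\langle p\rangle(\lambda)=\sum_\mu q^{2(\mu,\lambda)}\phi_\mu,$$
where $\phi_\mu$ is the contraction of $\phi$ over the weight space $L(\nu)[\mu]$. By the Parthasarathy–Ranga Rao–Varadarajan description of tensor products (see [Lu, §23.3]), the map $\phi\mapsto\phi_\nu$ is injective, with image
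$$V[0]_\nu=\{v\in V[0]:E_i^{(\nu,\alpha_i^\vee)+1}v=0\text{ for all }i\}.$$
Comparing highest exponents and using Lemma 3.1 gives the decomposition and the embedding. For $V=\mathbf 1$ and $\phi=\sum l_j^*\otimes K_{2\rho}l_j$ we get $\langle p\rangle=\mathrm{ch}\,L(\nu)$. These characters form a basis of $Z$.

(b) The dual canonical basis of $V[0]$ is compatible with all the kernels $\ker E_i^k$ [Ka]. For a basis vector $b$, let $\nu_b$ be the dominant weight with $(\nu_b,\alpha_i^\vee)=\max\{k:E_i^kb\ne0\}$. Then $V[0]_\nu$ is spanned by those $b$ with $\nu-\nu_b\in X^+$. Choose $p_b$ in the summand $\nu_b$ with leading term $b\,t^{\nu_b}$.

A highest term of any $\langle p\rangle$ has the form $v\,t^\nu$, with $\nu\in X^+$ and $v\in V[0]_\nu$. It is removed by subtracting a combination of the elements $\mathrm{ch}\,L(\nu-\nu_b)\,p_b$. By induction the $p_b$ generate.

Take a very general point $\lambda$ on a component of the divisor $t^\alpha=q_\alpha^{2n}$. Then $\Phi_\lambda=\{\pm\alpha\}$ and $\lambda$ is dominant. By (O1), $\mathrm{ch}\,L(\lambda)=\mathrm{ch}\,M(\lambda)-\mathrm{ch}\,M(\lambda-n\alpha)$. The value $\langle p\rangle(\lambda)$ depends only on the image of $p$ in $\mathrm{Hom}(M(\lambda),V\otimes L(\lambda))$. This space has dimension $\dim V[0]-\dim V[n\alpha]$. So our matrix has corank at least $\dim V[n\alpha]$ along the divisor, and the right side of (3) divides the left.

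Put $m_\alpha=\sum_{n>0}\dim V[n\alpha]$ and $\nu_V=\sum_b\nu_b$. By $\mathfrak{sl}_2$ theory, $(\nu_V,\alpha_i^\vee)=m_{\alpha_i}$. Since $m_\alpha$ is $W$-invariant, this gives $2\nu_V=\sum_{\alpha>0}m_\alpha\alpha$.

The determinant has leading term $t^{\nu_V}$, and its exponents lie between $w_0\nu_V$ and $\nu_V$. Their heights therefore differ by at most $2\,\mathrm{ht}(\nu_V)$. The right side of (3) attains this difference. So the quotient is homogeneous for height. It is a monomial, because the top terms of both sides are monomials. ∎

By (a) and the product formula for the $c_L$, the category $\mathcal A$ is the category of free modules over $\mathcal O_q(G)=\bigoplus L^*\otimes L$. It acts faithfully on the family of all Verma modules.

The ring $Z$ acts on $V\in\mathcal A$ on the left by $z\otimes1_V$ and on the right by $1_V\otimes z$. Given $\lambda$, we form $-\otimes_ZR$ using the right action and the map $z\mapsto z(\lambda+x)$.

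**Proposition 3.3.** *The right $Z$-modules $\mathcal A(V,V')$ are finitely generated. If $\lambda$ is dominant and good, then*
$$\mathcal A(V,V')\otimes_ZR\ \xrightarrow{\ \sim\ }\ \mathrm{Hom}(V\otimes\hat M(\lambda),V'\otimes\hat M(\lambda)).$$

*Proof.* By duality we may take $V=\mathbf 1$. The target is then free of rank $\dim V'[0]$, by (O2) and (O3).

Let $G$ be simply connected. The module $M(\lambda)$ contains a simple Verma module $M(\lambda')$, generated by a singular vector of minimal weight. By (O1), the function (3) is nonzero at $\lambda'$. So the $p_b$ act linearly independently on $M(\lambda')$, and hence on $M(\lambda)$. By Nakayama's lemma they map to a basis of the target. They generate the source, so the map is bijective.

In general let $\tilde G\to G$ be the universal cover, with kernel $\Gamma$. By Proposition 3.2(a), $\mathcal A_G(\mathbf 1,V')=\mathcal A_{\tilde G}(\mathbf 1,V')^\Gamma$. This gives finite generation. If $\lambda$ is regular, $\Gamma$ acts freely on the fibre of $\tilde T/W\to T/W$ over $\chi_\lambda$. The two modules then have the same base change to $R$, by Galois descent. ∎

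## 4. Reduction to one central character

For $\chi\in T/W$ let $\hat Z_\chi$ be the completion of $Z$ at the maximal ideal $\mathfrak m_\chi$. Let $\mathcal A_\chi$ be the idempotent completion of the category with morphism spaces $\mathcal A(V,V')\otimes_Z\hat Z_\chi$.

Its endomorphism algebras are finite over $\hat Z_\chi$. So the left action of $Z$ splits $V$ into finitely many summands ${}_{\chi'}V_\chi$, where a power of $\mathfrak m_{\chi'}$ acts on ${}_{\chi'}V_\chi$ through $\mathrm{End}({}_{\chi'}V_\chi)\,\mathfrak m_\chi$. Accordingly $\mathcal A_\chi=\bigoplus_{\chi'}{}_{\chi'}\mathcal A_\chi$.

Only characters $\chi'$ of the same type as $\chi$ occur. Indeed, by (O3) and faithfulness on Verma modules, $z\otimes1_V$ is killed by the polynomial $\prod_\mu(u-z(\cdot+\mu))^{\dim V[\mu]}\in Z[u]$, with coefficients acting on the right.

The tensor product extends by continuity to compositions
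$${}_{\chi''}\mathcal A_{\chi'}\times{}_{\chi'}\mathcal A_\chi\to{}_{\chi''}\mathcal A_\chi.$$
We obtain a 2-category $\mathfrak A_\xi$ whose objects are the central characters of type $\xi$. Its 1-morphisms have duals, obtained by cutting the duality maps of $\mathcal C$ with idempotents. They also act on $\hat{\mathcal O}$.

An admissible braided module category splits under $Z$ as $\bigoplus_\chi\mathcal M_\chi$. The summands of type $\xi$ form a representation of $\mathfrak A_\xi$, in which each object of $\mathcal M_\chi$ is killed by a power of $\mathfrak m_\chi$. Conversely, such representations give back an $\mathcal A$-module category, by setting $V\triangleright M=\bigoplus_{\chi'}{}_{\chi'}V_\chi M$ for $M\in\mathcal M_\chi$.

Fix a dominant regular $\lambda\in\xi$, and put
$$\chi=\chi_\lambda,\qquad\mathcal P={}_\chi\mathcal A_\chi.$$
Expansion at $\lambda$ identifies $\hat Z_\chi$ with $R$. By Lemma 2.1 and Proposition 3.3,
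$$F\mapsto F\hat M(\lambda)\ \text{ is an equivalence from }\mathcal A_\chi\text{ to the projectives of }\hat{\mathcal O}\text{ with weights in }\lambda+X.\tag{4}$$

The next lemma adapts Bernstein's trace formula [Be].

**Lemma 4.1.** *For every $\chi'$ of type $\xi$ there are $F\in{}_\chi\mathcal A_{\chi'}$ and $F'\in{}_{\chi'}\mathcal A_\chi$ such that $\mathbf 1_{\chi'}$ is a summand of $F'F$.*

*Proof.* Write $\chi'=\chi_{\lambda'}$ with $\lambda'\in\lambda+X$ dominant. Suppose $\lambda'$ is regular. By (4), applied to $\lambda$ and to $\lambda'$, there are $F,F'$ with $F\hat M(\lambda')\cong\hat M(\lambda)$ and $F'\hat M(\lambda)\cong\hat M(\lambda')$. Then $F'F\cong\mathbf 1$. So in general it suffices to split $\mathbf 1_{\chi'}$ off a composite passing through some regular character.

For $z\in Z$, let $\mathrm{tr}_V(z)\in Z$ be the composite
$$\mathbf 1\to V^*\otimes V\xrightarrow{1\otimes z\otimes1}V^*\otimes V\to\mathbf 1.$$
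Put $\delta=\sum_w\mathrm{sgn}(w)t^{w\rho}$. Taking quantum traces on $V\otimes L(\nu)$ for large $\nu\in X^+$, and using Zariski density, gives
$$\delta\cdot\mathrm{tr}_V(z)=\sum_\mu\dim V[\mu]\,(\delta z)(\cdot+\mu).$$
Let $\sum c_jV_j$ be the virtual representation with character $\sum_wt^{w\mu}$. Then $\sum c_j\mathrm{tr}_{V_j}(z)=\partial(h_z)$, where
$$h_z=(\delta z)(\cdot+\mu),\qquad\partial:t^\rho S\to Z,\quad\partial h=\delta^{-1}\sum_w\mathrm{sgn}(w)\,wh.$$
The map $\partial$ is $Z$-linear, and $\partial(t^\rho)=1$.

Choose $\mu\in X$ such that translation by $\mu$ takes the orbit $Wt_{\lambda'}$ to regular, pairwise non-conjugate points. This excludes only finitely many proper affine subspaces. At those points $T\to T/W$ is étale and $\delta\neq0$. By the Chinese remainder theorem we can choose $z$ with $h_z\equiv t^\rho$ modulo $\mathfrak m_{\chi'}t^\rho S$. We can also make $z$ vanish to high order at the finitely many non-regular $\chi''$ for which some ${}_{\chi''}(V_j)_{\chi'}$ is nonzero.

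Now $\sum c_j\mathrm{tr}_{V_j}(z)$ is a unit of $\hat Z_{\chi'}$. It is a sum of endomorphisms of $\mathbf 1_{\chi'}$ that factor through the composites ${}_{\chi'}(V_j^*)_{\chi''}\circ{}_{\chi''}(V_j)_{\chi'}$. The terms with $\chi''$ non-regular lie in the maximal ideal. So some term with $\chi''$ regular is a unit. ∎

**Proposition 4.2.** *The assignment $\mathcal M\mapsto\mathcal M_\chi$ is an equivalence from admissible braided module categories of type $\xi$ to $\mathcal P$-module categories in which each object is killed by a power of $\mathfrak m$. It preserves and reflects Hom-finiteness and semisimplicity.*

*Proof.* This is a condensation argument in the sense of [GJ]. Work first with all idempotent complete representations of $\mathfrak A_\xi$. For each $\chi'$ choose $i:\mathbf 1_{\chi'}\to F'F$ and $p:F'F\to\mathbf 1_{\chi'}$ with $pi=1$. For $M,N\in\mathcal M_{\chi'}$, the map
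$$\varrho:\mathrm{Hom}(FM,FN)\to\mathrm{Hom}(M,N),\qquad\varrho(g)=p_N\,F'(g)\,i_M,$$
is a retraction of $f\mapsto Ff$. It is compatible with morphisms of representations.

Let $\Psi$ be a morphism of representations that is an equivalence at $\chi$. It is fully faithful at $\chi'$, because a retract of a bijection is a bijection. It is essentially surjective at $\chi'$, because each object $M'$ is a summand of $F'FM'$, which lies in the image. So $\Psi$ is an equivalence.

For a $\mathcal P$-module category $\mathcal N$, define a representation by
$$\tilde{\mathcal N}_{\chi'}=\mathrm{Fun}_{\mathcal P}({}_\chi\mathcal A_{\chi'},\mathcal N).$$
Then $\tilde{\mathcal N}_\chi\simeq\mathcal N$. The canonical morphism $\mathcal M\to\widetilde{\mathcal M_\chi}$ is an equivalence at $\chi$, hence everywhere. So the two constructions are mutually inverse.

Admissibility passes from $\chi$ to $\chi'$ because $M$ is a summand of $F'FM$. Hom-finiteness passes by $\varrho$. Finally, suppose $\mathrm{End}(FM)$ is semisimple, and let $f\in\mathrm{End}(M)$. Then $Ff=Ff\circ g\circ Ff$ for some $g$, so $f=f\varrho(g)f$. A finite-dimensional algebra with this property is semisimple. ∎

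## 5. A monoidal Whittaker functor

We use Whittaker coinvariants as a Soergel functor, as in the classical case [Ba, BF]. The algebra $U^-$ usually has no nondegenerate characters. Sevostyanov [Se] repaired this by a Cartan twist. We need a twist adapted to both lattices $X$ and $Y$.

### 5.1 The twist

Use Bourbaki's numbering. Put $\epsilon_{ii}=1$, $\epsilon_{ij}=(\alpha_i,\alpha_j^\vee)$ for $i<j$, and $\epsilon_{ij}=0$ for $i>j$.

**Lemma 5.1.** *There are $\beta_i\in X$ and $\eta_j\in Y$ with $(\beta_i,\alpha_j^\vee)+(\alpha_i,\eta_j)=\epsilon_{ij}$.*

*Proof.* Let $P$ and $P^\vee$ be the weight and coweight lattices. We must show that $\epsilon=\sum\epsilon_{ij}\varpi_i^\vee\otimes\varpi_j$ lies in $P^\vee\otimes X+Y\otimes P$. Equivalently, it must vanish in $(P^\vee/Y)\otimes(P/X)$. The orders of these two factors multiply to $|P/\mathbb Z\Phi|$, so the tensor product is zero outside types A and D.

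In type $A_{n-1}$ it is cyclic of some order $k$ with $k^2\mid n$. The class of $\epsilon$ is
$$\sum_{i=1}^{n-1}\big(i^2-i(i+1)\big)=-\binom n2\equiv0\pmod k.$$

In type $D_n$ it is nonzero only for $SO_{2n}$ and the half-spin groups, and then it is $\mathbb Z/2$. Put $I=\{i:\varpi_i^\vee\notin Y\}$ and $J=\{j:\varpi_j\notin X\}$. For $SO_{2n}$ we have $I=J=\{n-1,n\}$. For a half-spin group, each of $I$ and $J$ consists of $1,3,\dots,n-3$ and one of $n-1,n$, and $I=J$ exactly when $4\mid n$. No node of $I$ is adjacent to a node of $J$. So the class is $|I\cap J|$, which is even in every case. ∎

Define a linear map $D$ and elements $\gamma_i$, $f_i$ by
$$D\alpha_i=\beta_i+d_i\eta_i-\tfrac12\alpha_i,\qquad\gamma_i=d_i\eta_i-\beta_i+\tfrac12\alpha_i,\qquad f_i=F_iK_{\gamma_i}.$$
Since $d_j\epsilon_{ij}+d_i\epsilon_{ji}=(\alpha_i,\alpha_j)$, the map $D$ is antisymmetric.

From now on we conjugate the coproduct by the operator that acts by $q^{(D\mu,\nu)}$ on tensors of weights $(\mu,\nu)$, and we transport the braiding. This is a monoidal equivalence, so §§2–4 are unaffected. The new coproduct satisfies
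$$\Delta f_i=f_i\otimes K_{-2\beta_i}+K_{2d_i\eta_i}\otimes f_i.\tag{5}$$

For $i\ne j$ we have $(\gamma_j,\alpha_i)-(\gamma_i,\alpha_j)=d_j\epsilon_{ij}-d_i\epsilon_{ji}=\pm(\alpha_i,\alpha_j)$. Put $m=1-(\alpha_j,\alpha_i^\vee)$. The Serre relations become
$$\sum_k(-1)^k\begin{bmatrix}m\\k\end{bmatrix}_{q_i}q_i^{\mp k(m-1)}f_i^{m-k}f_jf_i^k=0.$$
By the $q$-binomial theorem the coefficients sum to zero. So the algebra $\mathbf f$ generated by the $f_i$ has the character $f_i\mapsto1$. Define
$$\mathrm{Wh}(N)=N\Big/\sum_i(f_i-1)N,$$
and write $[m]$ for the class of $m\in N$.

Modules with a Verma flag are free over $\mathbf f$, or over $\mathbf f\otimes R$ in the deformed case. So $\mathrm{Wh}$ is exact on short exact sequences of such modules. The map $v\mapsto[v\otimes v_\lambda]$ gives identifications
$$\mathrm{Wh}(V\otimes M(\lambda))=V,\qquad\mathrm{Wh}(V\otimes\hat M(\lambda))=V\otimes R.$$

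Let $m$ have weight $\nu$. By (5),
$$[v\otimes f_im]=[(1-q^{-2(\beta_i,\nu)}f_i)K_{-2d_i\eta_i}v\otimes m].$$
Iterating, and using $(\beta_i+d_i\eta_i,\alpha_i)=d_i$, we get
$$[v\otimes f_i^nm]=\Big[\prod_{k=0}^{n-1}\big(1-q^{-2(\beta_i,\nu)}q_i^{2k}f_i\big)K_{-2nd_i\eta_i}v\otimes m\Big]=[A_i(\nu,q_i^{2n})v\otimes m].\tag{6}$$
Here, by the $q$-binomial theorem,
$$A_i(\nu,u)=\sum_{j\ge0}(-1)^jq^{-2j(\beta_i,\nu)}q_i^{j(j-1)}\prod_{l=0}^{j-1}\frac{1-uq_i^{-2l}}{1-q_i^{2l+2}}\ f_i^j\,u^{-\eta_i},$$
and $u^{-\eta_i}$ acts on $V[\mu]$ by $u^{-(\mu,\eta_i)}$. The sum is finite on $V$. Since $\beta_i\in X$ and $\eta_i\in Y$, the operator
$$A_i(\lambda):=A_i(\lambda,t^{\alpha_i}(\lambda))$$
is an invertible triangular matrix with entries in $S$.

**Lemma 5.2.** *Identify $M(\lambda)=\mathbf f\,v_\lambda$ with $\mathbf f$. Morphisms of $\mathcal A$ act on the spaces $V\otimes M(\lambda)$, and on their coinvariants, by matrices with entries in $S$.*

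*Proof.* The entries are linear combinations of exponentials in $\lambda$. So it suffices to prove periodicity under $\zeta\in\tau^{-1}Y$.

There is a one-dimensional module $\mathbb C_\zeta$ of weight $\zeta$, and its double braiding with $\mathcal C$ is trivial. Hence $e_{V,N\otimes\mathbb C_\zeta}=e_{V,N}\otimes1$. By (5), $f_i$ acts on $N\otimes\mathbb C_\zeta$ as $f_i\otimes1$. So the isomorphism $M(\lambda)\otimes\mathbb C_\zeta\cong M(\lambda+\zeta)$ is the identity of $\mathbf f$. This proves periodicity. The statement for coinvariants follows from (6). ∎

Thus $V\mapsto V\otimes S$ is a functor on $\mathcal A$.

### 5.2 Descent to $T/W$

The following action is a version of the dynamical Weyl group [EV] that has no poles.

**Proposition 5.3.** *The formula $(s_ib)(\lambda)=A_i(\lambda)\,b(s_i\cdot\lambda)$ defines a semilinear action of $W$ on $V\otimes S$, commuting with the morphisms of $\mathcal A$. Put*
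$$\kappa(V)=(V\otimes S)^W.$$
*For good $\lambda$, expansion at $\lambda$ is an isomorphism $\kappa(V)\otimes_ZR\cong\mathrm{Wh}(V\otimes\hat M(\lambda))$.*

*Proof.* The identities may be checked at $\lambda\in X^+$. Put $n=(\lambda+\rho,\alpha_i^\vee)$. By (6), $A_i(\lambda)$ is the map induced on coinvariants by the embedding
$$M(s_i\cdot\lambda)\to M(\lambda),\qquad v_{s_i\cdot\lambda}\mapsto f_i^nv_\lambda.\tag{7}$$
It therefore commutes with the morphisms of $\mathcal A$.

By the quantum Verma identities [Lu, §39.3], the composites of the embeddings (7) along two reduced words for $w$ are proportional. Both send the generator to a monomial in the $f_i$ applied to $v_\lambda$. Applying the character $f_i\mapsto1$ shows that they are equal. This gives the braid relations.

By (6), the identity $A_i(\lambda,q_i^{2n})A_i(\lambda-n\alpha_i,u)=A_i(\lambda,q_i^{2n}u)$ holds for $u=q_i^{2k}$, $k\ge0$. So it holds for all $u$. Taking $u=q_i^{-2n}$ gives $s_i^2=1$.

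By Kempf's descent lemma, the last assertion holds if the stabiliser of $t_\lambda$ acts trivially on the fibre $V$. For regular $\lambda$ there is nothing to check. For simply connected $G$, Steinberg's theorem says that the stabiliser is generated by the $s_\alpha$ with $t^\alpha(\lambda)=1$. After conjugating by $W$ we may take $\alpha=\alpha_i$. Then $A_i(\lambda)=A_i(\lambda,1)=1$. ∎

The two actions of $Z$ make $\kappa$ a functor from $\mathcal A$ to $Z$-bimodules, with $\kappa(\mathbf 1)=Z$.

### 5.3 The monoidal structure

Let $Q=\mathrm{Frac}\,R$. Let $N\in\hat{\mathcal O}$ have a Verma flag and weights in a single coset of $X$. The modules $\hat M(\nu)_Q$, for $\nu$ in that coset, have distinct central characters. So $N_Q$ is a direct sum of simple Verma modules. For $b\in\kappa(V)$ define a map, natural in $N_Q$, by
$$b_N:\mathrm{Wh}(N)_Q\to\mathrm{Wh}(V\otimes N)_Q,\qquad[m]\mapsto[b(\nu+x)\otimes m],$$
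for $m$ singular of degree $\nu$. The next lemma controls its poles.

**Lemma 5.4.** *Suppose the weights of $N$ lie in $\lambda+X$ and $\Phi_\lambda\subset\{\pm\alpha_i\}$. Put $h=(x,\alpha_i)\in R$.*

(a) *The $R$-module $\mathrm{Wh}(N)$ is spanned by the classes of singular vectors of $N$ and of vectors*
$$y=y_0+h^{-1}f_i^nm\in N.$$
*Here $m\in N$ is singular of degree $\nu$, $n=n_{\alpha_i}(\nu)>0$, and $y_0\in N_Q$ is singular of degree $\nu-n\alpha_i$.*

(b) *We have $b_N(\mathrm{Wh}(N))\subset\mathrm{Wh}(V\otimes N)$.*

*Proof.* (a) By (O2) we may assume that $N$ belongs to one linkage class. This class is $\{\nu\}$ or $\{\nu,\nu-n\alpha_i\}$, and the corresponding weight spaces generate $N$ over $\mathbf f$. All vectors of $N[\nu]$ are singular.

Let $y\in N[\nu-n\alpha_i]$. For weight reasons, $E_jy=0$ for $j\ne i$, and $E_iy\in f_i^{n-1}N[\nu]$. For $m\in N[\nu]$, the $\mathfrak{sl}_2$ relations show that $E_if_i^nm$ is a unit times $(t^{\alpha_i}(\nu+x)-q_i^{2n})f_i^{n-1}m$. This is a unit times $hf_i^{n-1}m$. So $y-h^{-1}f_i^nm$ is singular for a suitable $m$.

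(b) The claim is clear on singular vectors of $N$. For $y$ as in (a), put $\nu'=\nu-n\alpha_i$. By (6),
$$b_N[y]=[b(\nu'+x)\otimes y]+h^{-1}\Big[\big(b(\nu+x)-A_i(\nu+x,q_i^{2n})\,b(\nu'+x)\big)\otimes m\Big].$$
On the hyperplane $h=0$ we have $t^{\alpha_i}(\nu+x)=q_i^{2n}$, and $\nu'+x$ has the same image in $T$ as $s_i\cdot(\nu+x)$. Since $s_ib=b$, the difference in the second term is divisible by $h$. ∎

**Proposition 5.5.** *There is an associative unital product*
$$*:\kappa(V)\otimes_Z\kappa(V')\to\kappa(V\otimes V'),$$
*natural for morphisms of $\mathcal A$, such that for every $\lambda$*
$$(b*b')(\lambda+x)=b_{V'\otimes\hat M(\lambda)}\big(b'(\lambda+x)\big).\tag{8}$$

*Proof.* *Rationality.* Let $T'\subset T$ be the set of points $t_\lambda$ at which the characters $\chi_{\lambda+\mu}$, for distinct weights $\mu$ of $V'$, are distinct. It is a dense $W$-stable open set. Over $T'$ the module $V'\otimes M(\lambda)$ is a direct sum of Verma modules. So we can write uniquely $b'(\lambda)=\sum_\mu[m_\mu]$, with $m_\mu$ of weight $\lambda+\mu$ and central character $\chi_{\lambda+\mu}$. Put
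$$(b*b')(\lambda)=\sum_\mu[b(\lambda+\mu)\otimes m_\mu]\in V\otimes V'.$$
By Lemma 5.2, the eigenspaces of $Z$ in each weight space form vector bundles on $T'$. Together with (6), this shows that $b*b'$ is a regular function on $T'$. It is thus a rational function on $T$, and it satisfies (8).

*Invariance.* Take $\lambda\in X^+$ far from the walls, with $t_\lambda\in T'$. Such points are Zariski dense. Write $b'(s_i\cdot\lambda)=\sum[m'_\mu]$, with $m'_\mu$ singular of weight $s_i\cdot(\lambda+\mu)$.

The embedding (7) takes $m'_\mu$ into a sum of copies of $M(\lambda+\mu)$. So its image is $f_i^{n_\mu}m_\mu$, where $n_\mu=(\lambda+\mu+\rho,\alpha_i^\vee)$ and $m_\mu$ is singular of weight $\lambda+\mu$. Invariance of $b'$ gives $b'(\lambda)=\sum[m_\mu]$. By (6) and invariance of $b$,
$$s_i(b*b')(\lambda)=\sum_\mu[b(s_i\cdot(\lambda+\mu))\otimes f_i^{n_\mu}m_\mu]=\sum_\mu[b(\lambda+\mu)\otimes m_\mu]=(b*b')(\lambda).$$

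*Regularity.* The group $W$ preserves $V\otimes V'\otimes S$, so the polar divisor of $b*b'$ is $W$-stable. At a very general point $t_\lambda$ of any prime divisor, $\Phi_\lambda$ has at most one positive root. So if there is a pole, there is one at a point with $\Phi_\lambda\subset\{\pm\alpha_i\}$ for some $i$. This contradicts (8) and Lemma 5.4(b).

*Compatibilities.* For a morphism $\phi$ of $\mathcal A$ we have
$$(b*b')_N=b_{V'\otimes N}\circ b'_N,\qquad(\phi b)_N=\mathrm{Wh}(\phi_N)\circ b_N.$$
Both hold for Verma modules by definition, hence for all $N$ by naturality. The first gives associativity. The second gives naturality in $V$, and naturality of $b_N$ in $N$ gives naturality in $V'$. Finally, $z*b$ and $b*z$ are the left and right actions of $z\in\kappa(\mathbf 1)=Z$. ∎

**Proposition 5.6.** *Let $\lambda$ be good. Let $N$ be a summand of $V'\otimes\hat M(\lambda)$ whose Verma factors all have good highest weights. Then $b\otimes u\mapsto b_N(u)$ is an isomorphism*
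$$\kappa(V)\otimes_Z\mathrm{Wh}(N)\to\mathrm{Wh}(V\otimes N).$$

*Proof.* By Proposition 5.3, $\kappa(V')$ spans $\mathrm{Wh}(V'\otimes\hat M(\lambda))$ over $R$. So by (8) the map is defined without denominators.

Let $N'\subset N$ be a term of a Verma flag. The quotient $\mathrm{Wh}(V\otimes N)/\mathrm{Wh}(V\otimes N')$ is free over $R$. By naturality over $Q$, the map therefore respects the flag. On each Verma factor it is the isomorphism of Proposition 5.3. Its source is right exact in $N$ and its target is exact, so induction on the length of the flag finishes the proof. ∎

**Lemma 5.7.** *Let $\lambda$ be dominant, and let $N$ have a Verma flag and weights in $\lambda+X$. Then $\phi\mapsto[\phi(v_\lambda)]$ is an isomorphism*
$$\mathrm{Hom}(\hat M(\lambda),N)\cong\{u\in\mathrm{Wh}(N):zu=z(\lambda+x)u\text{ for all }z\in Z\}.$$

*Proof.* By (O2) and (O3), the map $\mathrm{Hom}(\hat M(\lambda),N)\otimes_R\hat M(\lambda)\to N$ is injective, and its cokernel $N''$ has a flag with factors $\hat M(\nu)$, $\nu\ne\lambda$. Apply $\mathrm{Wh}$. On $\mathrm{Wh}(\hat M(\nu))=R$, the ring $Z$ acts by $z\mapsto z(\nu+x)$, which differs from $z\mapsto z(\lambda+x)$. So no nonzero element of $\mathrm{Wh}(N'')$ satisfies the condition. ∎

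## 6. Proofs of Theorems A, B and C

Keep $\lambda$, $\chi$ and $\mathcal P$ from §4. The functor $V\mapsto\kappa(V)\otimes_Z\hat Z_\chi$ extends to $\mathcal A_\chi$. On $\mathcal P$ it gives a functor
$$\hat\kappa:\mathcal P\to R\text{-bimodules},\qquad\hat\kappa(F)=\mathrm{Wh}(F\hat M(\lambda)).$$

**Theorem 6.1.** *The functor $\hat\kappa$ is a monoidal equivalence $\mathcal P\simeq\mathbb S_\xi$.*

*Proof.* The product $*$ induces associative maps $\hat\kappa(F)\otimes_R\hat\kappa(F')\to\hat\kappa(FF')$. They are isomorphisms by Proposition 5.6, since all Verma factors of $F'\hat M(\lambda)$ have the regular central character $\chi$.

By (4) and Lemma 5.7, $\hat\kappa$ is bijective on morphisms out of $\mathbf 1$. It is monoidal and $\mathcal P$ is rigid, so it is fully faithful.

By (4), the indecomposable objects of $\mathcal P$ are the $\theta_w$, $w\in W_\xi$, defined by $\theta_w\hat M(\lambda)=\hat P(w\bullet\lambda)$. Since $z(w\bullet\lambda+x)=z(\lambda+w^{-1}x)$, we have
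$$\mathrm{Wh}(\hat M(w\bullet\lambda))=R_w.$$
For $g\in\Omega_\xi$ the weight $g\bullet\lambda$ is dominant. Hence $\hat\kappa(\theta_g)=R_g$.

Let $s=s_\alpha$ be a simple reflection of $W_\xi^\circ$. The only step as in (O1) that ends at $s\bullet\lambda$ starts at $\lambda$. The sum formula then gives $[M(\lambda):L(s\bullet\lambda)]=1$. By (O3), the bimodule $B=\hat\kappa(\theta_s)$ is an indecomposable extension
$$0\to R\to B\to R_s\to0.$$
Its dual is an indecomposable object in the image of $\hat\kappa$, with submodule $R_s$ and quotient $R$. The only indecomposable object in the image with these two factors is $B$. So $B$ also surjects onto $R$.

Thus $B\subset R\oplus R_s$, with both projections onto. The ideal $I=B\cap R$ is principal, and it is proper because $B$ is indecomposable. The bimodule $R/I$ is a quotient of $R_s$, so $I$ contains $h=(x,\alpha)$. Hence $I=(h)$. After rescaling by a unit,
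$$B=\{(a,a')\in R\oplus R_s:a\equiv a'\bmod h\}\cong B_s.$$

So the image of $\hat\kappa$ contains $\mathbb S_\xi$, and it has exactly $|W_\xi|$ indecomposable objects. It remains to see that $\mathbb S_\xi$ has at least this many. Let $w=s_1\cdots s_k$ be reduced in $W^\circ_\xi$, and let $g\in\Omega_\xi$. Over $Q$, the bimodule $R_g\otimes B_{s_k}\otimes\dots\otimes B_{s_1}$ is the sum of $R_{wg}$ and of terms $R_{w'g}$ with $w'$ shorter than $w$. The indecomposable summands containing $R_{wg}$ are therefore pairwise non-isomorphic. ∎

**Proof of Theorem A.** Decompose by type as in §4. Then apply Proposition 4.2 and Theorem 6.1. ∎

**Proof of Theorem B.** Let $\mathcal N\in\mathrm{Mod}(\mathbb S_\xi)$ be semisimple. The ideal $\mathfrak m$ acts on each object by central nilpotent endomorphisms, hence by zero.

On the middle factor of $B_s\otimes_RB_s=R\otimes_{R^s}R\otimes_{R^s}R$, multiplication by $h=(x,\alpha)$ and the operator $\partial_s=h^{-1}(1-s)$ satisfy $h\partial_s+\partial_sh=2$. Multiplication by $h$ acts as zero on $B_sB_sM$ for every $M\in\mathcal N$. So $B_sB_sM=0$. Since $B_sB_s\cong B_s\oplus B_s$, we get $B_sM=0$.

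Thus the action factors through the quotient of $\mathbb S_\xi$ by the monoidal ideal generated by $\mathfrak m$ and the objects $B_s$. Any word in the generators that involves some $B_s$ is isomorphic to one of the form $B_{s'}\otimes_RB$. Such a bimodule has no summand $R_g$. Indeed, after reducing modulo $\mathfrak m$ on the right and modulo $\mathfrak m\cap R^{s'}$ on the left, it is free over $R/(\mathfrak m\cap R^{s'})R\cong\mathbb C[h]/(h^2)$, whereas $R_g$ reduces to $\mathbb C$.

It follows that the quotient is $\mathrm{Vec}_{\Omega_\xi}$ with trivial associator, via $g\mapsto R_{g^{-1}}$. Its indecomposable semisimple module categories are classified by conjugacy classes of pairs $(H,\psi)$ [Os]. Theorem A now gives the classification.

For the last assertion, let $F\in\mathcal P$. Then
$$\mathrm{Hom}(F\hat M(\lambda),\theta_sL(\lambda))=\mathrm{Hom}(\theta_sF\hat M(\lambda),L(\lambda))=0,$$
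because $\theta_sF$ has no summand $\mathbf 1$. So $\theta_sL(\lambda)=0$. Each $\theta_g$ is invertible, so $\theta_gL(\lambda)=L(g\bullet\lambda)$. The category generated by $L(\lambda)$ therefore corresponds to the regular $\mathrm{Vec}_{\Omega_\xi}$-module, which is the case $H=1$. ∎

**Proof of Theorem C.** Realise the root datum of $G^\vee$ on the same space $\mathfrak h^*$. Its roots are the $\alpha^\vee$, and its character lattice is $Y$. Its normalised form is $r(\cdot,\cdot)$. So $d_{\alpha^\vee}=r/d_\alpha$, and its cocharacter lattice is $X/r$. Put $\tau^\vee=-1/(r\tau)$. The lattice defining $\mathcal E$ for $(G^\vee,\tau^\vee)$ is
$$Y+(\tau^\vee)^{-1}X/r=\tau\,(X+\tau^{-1}Y).$$
So $\lambda\mapsto\tau\lambda$ is a $W$-equivariant bijection of parameter spaces. Moreover
$$r(\tau\lambda,\alpha^\vee)\in\frac r{d_\alpha}\mathbb Z+r\tau\mathbb Z\iff(\lambda,\alpha)\in\tau^{-1}\mathbb Z+d_\alpha\mathbb Z.$$
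Corresponding parameters thus have the same simple reflections and the same group $\Omega_\xi$. They give the same category $\mathbb S_\xi$, and Theorem A applies to both sides.

At $\xi=0$ we have $\Omega_\xi=1$. By Theorem B, the representation category is then the only indecomposable semisimple object on each side. ∎

## 7. Proof of Theorem D

Now $G$ is simply connected, so every weight is good and $S$ is free over $Z$.

**Part (1).** Every central character has a dominant representative $\lambda$. So bijectivity of a map of right $Z$-modules can be tested after the flat base changes $-\otimes_ZR$ at dominant weights.

Propositions 5.3 and 5.6 then show that $*$ is an isomorphism. Propositions 3.3 and 5.3 and Lemma 5.7 show that $\kappa$ is bijective on morphisms out of $\mathbf 1$. By rigidity, $\kappa$ is fully faithful. ∎

**Lemma 7.1.** *Let $\varpi$ be minuscule, with stabiliser $W_\varpi$. Then $\kappa(L(\varpi))\cong S^{W_\varpi}$, where $z\in Z$ acts on the right by $z$ and on the left by $z(\cdot+\varpi)$.*

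*Proof.* Put $V=L(\varpi)$. The left action of $Z$ splits $V\otimes\mathrm{Frac}\,S$ into lines indexed by the weights $\mu\in W\varpi$, and $W$ permutes these lines. For $a\in S^{W_\varpi}$, let $\hat a$ act on the line $\mu=w\varpi$ by $a_\mu=wa$. This rational endomorphism commutes with $W$.

We claim that $\hat a$ is regular. As in Proposition 5.5, it suffices to check this on the vectors of Lemma 5.4(a), for $N=V\otimes\hat M(\lambda)$. If $y_0=0$ or $m=0$, then $[y]$ is an eigenvector. Otherwise $\mu=\nu-\lambda$ and $\mu-n\alpha_i$ are both weights of $V$. Then $n=1=(\mu,\alpha_i^\vee)$, so $n_{\alpha_i}(\lambda)=0$. Hence $s_i$ fixes the hyperplane $h=0$ pointwise in $T$, and $a_\mu-a_{s_i\mu}$ is divisible by $h$. Therefore
$$\hat a[y]=a_{s_i\mu}[y]+h^{-1}(a_\mu-a_{s_i\mu})[m]\in\mathrm{Wh}(N).$$

So $\kappa(V)$ is a module over $S^{W_\varpi}$, and both actions of $Z$ factor through this ring as stated. It is projective over $Z$ of rank $|W\varpi|$. It is therefore maximal Cohen–Macaulay of rank one over $S^{W_\varpi}$. That ring is a polynomial ring with one variable inverted, so $\kappa(V)$ is free of rank one over it. ∎

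**Part (2).** Write $\mathsf K(-)$ for the specialised K-theory in the statement, so that $\mathsf K(\mathrm{pt})=Z$. We use the cellular fibration lemma, the Künneth and localisation theorems, and the identity $K^T=K^G\otimes_{R(G)}R(T)$; see [CG, Chs. 5–6].

Each component of $Gr$ carries a tautological principal $G$-bundle. It is equivariant for $G$ and for a finite cover of loop rotation. Passing to this cover does not change $\mathsf K$, since roots of $q$ have been fixed. We normalise $\ell$ so that $(t,\ell)$ acts on the fibre at the fixed point $L_\nu\in Gr$ by $t\,\nu(\ell)$.

The variety $Gr^{\underline\lambda}$ is an iterated flag bundle associated with these bundles. Hence
$$\mathsf K(Gr^{\underline\lambda})\cong S^{W_{\lambda_m}}\otimes_Z\dots\otimes_ZS^{W_{\lambda_1}}\cong\kappa(V_{\underline\lambda}),$$
where the second isomorphism comes from Lemma 7.1 and part (1). The left action of $z$ restricts to $z(\cdot+\nu)$ at every $T$-fixed point over $L_\nu$.

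Put $\mathcal Y=Gr^{\underline\lambda}\times Gr^{\underline\mu}$, and let $\mathcal Z\subset\mathcal Y$ be the fibre product over $Gr$. By the Künneth theorem, $\mathsf K(\mathcal Y)$ is the space of right $Z$-linear maps $\mathsf K(Gr^{\underline\lambda})\to\mathsf K(Gr^{\underline\mu})$. The push-forward $\mathsf K(\mathcal Z)\to\mathsf K(\mathcal Y)$ carries convolution to composition. By part (1), it remains to show that it is injective, with image the bimodule maps. We may check this after applying $-\otimes_ZS$, that is, in $T$-equivariant K-theory.

We first construct a $T\times\mathbb C^\times$-stable affine paving of $\mathcal Y$ in which $\mathcal Z$ is a union of cells. Take a generic cocharacter $c$ whose attracting sets in $Gr$ are the orbits of the Iwahori subgroup $\mathcal I$. Each Białynicki-Birula cell $C\subset Gr^{\underline\lambda}$ maps into a single orbit $\mathcal IL_\nu$. A torus-stable unipotent subgroup of $\mathcal I$ acts simply transitively on that orbit. So there is an equivariant map $g:C\to\mathcal I$ such that $p\in C$ lies over $g(p)L_\nu$.

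The automorphism $(p,p')\mapsto(p,g(p)^{-1}p')$ of $C\times Gr^{\underline\mu}$ carries $\mathcal Z|_C$ to $C\times\mathcal F$, where $\mathcal F$ is the fibre of $Gr^{\underline\mu}$ over $L_\nu$. Pave $Gr^{\underline\mu}$ using the conjugate of $c$ by the translation $\nu$. For this cocharacter the attracting set of $L_\nu$ in $Gr$ is a single point, so $\mathcal F$ is a union of cells. This gives the paving.

The closures of the cells give a basis of the K-theory of $\mathcal Y$, and those in $\mathcal Z$ span the K-theory of $\mathcal Z$. So the push-forward is injective, and its image is a direct summand.

Each cell contains one fixed point, and all tangent weights at fixed points are nontrivial on $T$. So over $\mathrm{Frac}\,S$ the image is spanned by the fixed points of $\mathcal Z$. Up to scalars, these are the matrix units between fixed points that lie over the same $L_\nu$. The homomorphisms $z\mapsto z(\cdot+\nu)$ are distinct, so these matrix units span exactly the maps commuting with the left action of $Z$.

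The image and the space of bimodule maps are both saturated submodules, and they agree over $\mathrm{Frac}\,S$. They are therefore equal. ∎
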